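\documentclass[a4paper,10pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\CH{\mathcal{C}}
\def\EPS{\varepsilon}
\DeclareMathOperator{\RW}{rw}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\OSC}{osc}

\newtheorem{THE}{Theorem}[section]
\newtheorem{PROP}[THE]{Proposition}
\newtheorem{LEM}[THE]{Lemma}
\newtheorem{CRL}[THE]{Corollary}
\newtheorem{OBS}[THE]{Observation}
\theoremstyle{definition}
\newtheorem{RM}[THE]{Remark}
\newtheorem{EX}[THE]{Example}

\begin{document}

\title{The affine plank inequality for arbitrary convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Bang's affine plank conjecture: if a convex body in $\RR^d$ is covered by planks, then the sum of their relative widths is at least $1$.
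The proof assigns to a covering a nef divisor on a smooth toric variety and applies the Hodge index theorem on the two-dimensional strata of its support.
We then deduce Davenport's conjecture on homothets avoiding hyperplanes and a plank theorem for compact convex sets of infinite dimension.
\end{abstract}

\section{Introduction}\label{sect_intro}

By a \emph{plank} in $\RR^d$ we mean a set of the form
$$\Pi=\lbrace x\in\RR^d: a\leq\langle x,u\rangle\leq b\rbrace,$$
where $u\neq 0$ and $a<b$.
If $K\subset\RR^d$ is a \emph{convex body}, i.e. a compact convex set with non-empty interior, then the \emph{relative width} of $\Pi$ with respect to $K$ is the number
$$\RW_K(\Pi):=\frac{b-a}{\max_{x\in K}\langle x,u\rangle-\min_{x\in K}\langle x,u\rangle}.$$
Answering a question of Tarski, Bang \cite{bang} proved that the total euclidean width of planks covering $K$ is at least the minimal width of $K$.
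In the same paper, published in 1951, he asked whether the sum of their relative widths has to be at least $1$.
This stronger, affinely invariant statement is known as the \emph{affine plank conjecture}.

Ball \cite{ball} proved the conjecture for centrally symmetric bodies, and a short proof of his theorem was recently given by Akopyan and Polyanskii \cite{akopyanpolyanskii}.
Without symmetry it has been known in special cases, for example for two planks (see \cite{alexander}, \cite{gardner}, \cite{hunter}).
For arbitrary coverings of a convex body in $\RR^d$, Bakaev and Yehudayoff \cite{bakaevyehudayoff} obtained the lower bound $2/(1+\sqrt d)$, improving earlier bounds of order $1/d$.
Alexander \cite{alexander} showed that the conjecture is equivalent to a problem of Davenport on homothets of $K$ which avoid given hyperplanes.
Akopyan, Karasev and Petrov \cite{akp} related plank problems to subadditivity of symplectic capacities.

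Our main result, Theorem \ref{th_main}, confirms the conjecture for every convex body and any number of planks.
The argument uses complex algebraic geometry.
A covering by $n$ planks leads to a polytope $P\subset\RR^n$ which is circumscribed about the unit cube and has no lattice points in its interior.
On a smooth toric compactification $Y$ of $(\CC\setminus\lbrace0\rbrace)^n$ we represent the class of $P$ by an effective divisor $L$, whose support $B$ has simple normal crossings and contains the hypersurfaces $\lbrace z_j=1\rbrace$.
These hypersurfaces cut out $n$ curves $C_1,\ldots,C_n$ through the point $(1,\ldots,1)$, and $L\cdot C_k$ is the width of $P$ in the $k$-th coordinate direction.
The absence of interior lattice points gives $H^0(Y,K_Y+B)=0$.
The essential step, Lemma \ref{lem_corner}, says that this vanishing forces
$$\frac{1}{L\cdot C_1}+\ldots+\frac{1}{L\cdot C_n}\geq 1.$$

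Several ingredients of this scheme are classical.
The reduction to planks orthogonal to the coordinate axes goes back to Ohmann (see \cite{gardner}).
The use of the Hodge index theorem on toric varieties to prove inequalities for convex bodies is due to Khovanskii and Teissier (see \cite[Section 5.4]{fulton}).
On surfaces, base points of adjoint systems are confronted with that theorem in Reider's work \cite{reider}.
The relation between $H^0(Y,K_Y+B)$ and the combinatorics of $B$ is a part of Deligne's mixed Hodge theory \cite{deligne}.
Finally, the way in which we add up inequalities over two-dimensional strata follows the pattern of Garland's method \cite{garland}, with the Hodge index theorem in place of a spectral estimate for links.

The paper is arranged as follows.
Section \ref{sect_prelim} fixes the notation, collects the facts on normal crossing divisors and toric varieties which we need, and introduces the polytopes mentioned above.
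In Section \ref{sect_main} we state Theorem \ref{th_main} and derive from it Davenport's conjecture and an inequality for inscribed parallelepipeds.
The theorem is proved in Section \ref{sect_proof}.
In Section \ref{sect_infinite} we extend it to compact convex sets in locally convex spaces.

\section{Preliminaries}\label{sect_prelim}

We write $e_1,\ldots,e_n$ for the canonical basis of $\RR^n$ and we put $Q:=[0,1]^n$ and $\CC_*:=\CC\setminus\lbrace 0\rbrace$.
For a non-empty compact convex set $K\subset\RR^n$ and $u\in\RR^n$ let
$$h_K(u):=\max_{x\in K}\langle x,u\rangle,\qquad w_K(u):=h_K(u)+h_K(-u).$$
In particular, $h_Q(u)=\sum_j\max\lbrace u_j,0\rbrace$.

All varieties are complex.
If $Y$ is a smooth projective variety, then $K_Y$ is its canonical divisor.
For a divisor $D$ we abbreviate $H^0(Y,\OO_Y(D))$ to $H^0(Y,D)$.
A divisor $L$ with real coefficients is \emph{nef} if $L\cdot C\geq 0$ for every curve $C\subset Y$.

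\smallskip
Let $Y$ be a connected smooth projective variety of dimension $n\geq 2$.
A divisor $B=D_1+\ldots+D_r$ has \emph{simple normal crossings} if the $D_i$ are distinct smooth irreducible hypersurfaces and, at each point of $Y$, the differentials of local equations of those $D_i$ which pass through this point are linearly independent.
For $I\subset\lbrace 1,\ldots,r\rbrace$ put $D_I:=\bigcap_{i\in I}D_i$, with $D_\varnothing:=Y$.
A connected component $Z$ of a non-empty set $D_I$ is called a \emph{stratum}.
It is a smooth projective variety of codimension $\# I$, and it determines the set $I$, which we denote by $I(Z)$.
For each $J\subset I(Z)$ there is exactly one stratum $Z'\supset Z$ with $I(Z')=J$.

If $Z'\subset Z$ are strata and $I(Z')=I(Z)\cup\lbrace i\rbrace$ with $i\notin I(Z)$, then we set
$$[Z':Z]:=(-1)^{\#\lbrace l\in I(Z):\,l<i\rbrace}.$$
For all other pairs of strata we set $[Z':Z]:=0$.
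If $Z''\subset Z$ and $\dim Z''=\dim Z-2$, then exactly two strata $Z_1$, $Z_2$ lie strictly between them, and
\begin{equation}\label{eq_signs}
[Z'':Z_1][Z_1:Z]+[Z'':Z_2][Z_2:Z]=0.
\end{equation}
Let $\CH^q$ be the space of real functions on the finite set of strata of codimension $q$.
Define $\delta:\CH^q\to\CH^{q+1}$ by
\begin{equation}\label{eq_delta}
(\delta y)_{Z'}:=\sum_Z[Z':Z]\,y_Z.
\end{equation}
By \eqref{eq_signs} we have $\delta\circ\delta=0$.
Up to a shift of degrees, this is the augmented cochain complex of the dual complex of $B$.
The next lemma is well known (cf. \cite[Section 3.2]{deligne}); we include its short proof.

\begin{LEM}\label{lem_surjective}
If $H^0(Y,K_Y+B)=0$, then $\delta:\CH^{n-1}\to\CH^n$ is surjective.
\end{LEM}

\begin{proof}
Let $Y^q$ be the disjoint union of the strata of codimension $q$.
We identify sheaves on $Y^q$ with their direct images on $Y$.
The formula \eqref{eq_delta}, with $y_Z$ restricted to $Z'$, defines $\delta$ also on functions and differential forms on $Y^q$.
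The sequence of analytic sheaves
\begin{equation}\label{eq_resolution}
0\to\OO_Y(-B)\to\OO_{Y^0}\xrightarrow{\delta}\OO_{Y^1}\xrightarrow{\delta}\ldots\xrightarrow{\delta}\OO_{Y^n}\to 0
\end{equation}
is exact.
Indeed, take local coordinates in which $B=\lbrace t_1\cdots t_s=0\rbrace$, and group the monomials $t^m$ of a power series according to the set $J=\lbrace i\leq s:m_i=0\rbrace$.
This splits the complex of stalks of $\OO_{Y^\bullet}$ into a finite direct sum.
The summand with $J=\varnothing$ is the stalk of $\OO_Y(-B)$, placed in degree $0$.
Every other summand is the augmented cochain complex of the simplex with the vertex set $J$, tensored with a vector space, so it is exact.

Let $A^{q,l}$ be the space of smooth $(0,l)$-forms on $Y^q$.
By \eqref{eq_resolution} and the Dolbeault lemma, the total complex of the double complex $(A^{\bullet,\bullet},\delta,\bar\partial)$ is the complex of global sections of a fine resolution of $\OO_Y(-B)$.
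Its $n$-th cohomology is therefore $H^n(Y,\OO_Y(-B))$.
This space is Serre dual to $H^0(Y,K_Y+B)$, so it vanishes.

Let $N^{q,l}\subset A^{q,l}$ consist of the complex conjugates of holomorphic $l$-forms.
The components of $Y^q$ are compact K\"ahler manifolds, so these forms are closed and each Dolbeault class of type $(0,l)$ contains exactly one of them.
Moreover, $\delta(N^{q,l})\subset N^{q+1,l}$.
Thus $N^{\bullet,\bullet}\subset A^{\bullet,\bullet}$ is an inclusion of bounded double complexes which induces an isomorphism on $\bar\partial$-cohomology, and hence also on total cohomology.
As $\bar\partial=0$ on $N^{\bullet,\bullet}$, the cokernel of $\delta:N^{n-1,0}\to N^{n,0}$ is a direct summand of the $n$-th total cohomology, so it is zero.
It remains to note that $N^{q,0}=\CH^q\otimes\CC$.
\end{proof}

\smallskip
We turn to toric varieties, for which our reference is \cite{cls}.
Let $\Sigma$ be a complete fan in $\RR^n$ which is \emph{smooth}, i.e. each of its maximal cones is generated by a basis of $\ZZ^n$.
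Denote by $\Sigma(1)$ the set of primitive integer generators of its rays.
The toric variety $Y_\Sigma$ is a smooth compactification of the torus $T:=(\CC_*)^n$, and $Y_\Sigma\setminus T$ is the union of smooth irreducible hypersurfaces $E_\tau$, $\tau\in\Sigma(1)$.
We write $z_1,\ldots,z_n$ for the coordinates on $T$.

The variety $Y_\Sigma$ is covered by charts $U_\sigma\simeq\CC^n$ indexed by the maximal cones.
If $\sigma$ is generated by $\tau^1,\ldots,\tau^n\in\Sigma(1)$, then in the coordinates $t_1,\ldots,t_n$ of $U_\sigma$ we have
\begin{equation}\label{eq_chart}
z_j=\prod_{i=1}^n t_i^{\langle e_j,\tau^i\rangle},\qquad E_{\tau^i}\cap U_\sigma=\lbrace t_i=0\rbrace,
\end{equation}
and the remaining hypersurfaces $E_\tau$ do not meet $U_\sigma$.
We use the following standard facts.
\begin{enumerate}[(T1)]
\item Given two $n$-dimensional rational polytopes in $\RR^n$, there is a smooth complete fan $\Sigma$ which refines the fans of outer normal cones of both of them and for which $Y_\Sigma$ is projective (apply \cite[Theorem 11.1.9]{cls} to the fan of their Minkowski sum).
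\item If $\Sigma$ refines the fan of outer normal cones of a rational polytope $P$, then a positive multiple of $\sum_{\tau}h_P(\tau)E_\tau$ is base point free (\cite[Theorem 6.1.7]{cls}). In particular, this divisor is nef.
\item One may take $K_{Y_\Sigma}=-\sum_\tau E_\tau$ (\cite[Theorem 8.2.3]{cls}).
\item For integers $b_\tau$, the space $H^0(Y_\Sigma,\sum_\tau b_\tau E_\tau)$ is spanned by the monomials $z^{-m}$ such that $m\in\ZZ^n$ and $\langle m,\tau\rangle\leq b_\tau$ for all $\tau\in\Sigma(1)$ (\cite[Proposition 4.3.3]{cls}).
\end{enumerate}

\smallskip
For a vertex $\EPS\in\lbrace 0,1\rbrace^n$ of the cube $Q$ consider the closed orthant
$$O_\EPS:=\lbrace x\in\RR^n:(2\EPS_j-1)(x_j-\EPS_j)\geq 0\text{ for }j=1,\ldots,n\rbrace.$$
We call a set $P\subset\RR^n$ \emph{admissible} if
\begin{equation}\label{eq_admissible}
P=\lbrace x\in\RR^n:\langle x-\EPS,\tau_\EPS\rangle\leq 0\text{ for all }\EPS\in\lbrace 0,1\rbrace^n\rbrace,
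\end{equation}
where $\tau_\EPS\in\ZZ^n$ are primitive vectors such that $(2\EPS_j-1)\langle e_j,\tau_\EPS\rangle>0$ for all $\EPS$ and $j$.

\begin{OBS}\label{obs_admissible}
Let $P$ be an admissible set given by \eqref{eq_admissible}.
Then:
\begin{enumerate}[(i)]
\item\label{obs_polytope} $P$ is a bounded rational polytope containing $Q$,
\item\label{obs_facets} each $\tau_\EPS$ is an outer normal of a facet of $P$, and $h_P(\tau_\EPS)=h_Q(\tau_\EPS)=\langle\EPS,\tau_\EPS\rangle$,
\item\label{obs_hollow} for every $m\in\ZZ^n$ there is $\EPS$ such that $\langle m,\tau_\EPS\rangle\geq h_Q(\tau_\EPS)$.
\end{enumerate}
\end{OBS}

\begin{proof}
The signs of the coordinates of $\tau_\EPS$ give
\begin{equation}\label{eq_strict}
\langle x-\EPS,\tau_\EPS\rangle<0,\quad x\in Q\setminus\lbrace\EPS\rbrace.
\end{equation}

\eqref{obs_polytope}. The inclusion $Q\subset P$ follows from \eqref{eq_strict}.
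Given $v\neq 0$, choose $\EPS$ with $(2\EPS_j-1)v_j\geq 0$ for all $j$.
Then $\langle v,\tau_\EPS\rangle>0$, so $P$ contains no half-line in the direction $v$.
Hence $P$ is bounded.

\eqref{obs_facets}. By \eqref{eq_strict}, at the point $\EPS$ exactly one of the inequalities in \eqref{eq_admissible} is an equality, namely the one indexed by $\EPS$.

\eqref{obs_hollow}. Put $\EPS_j=1$ if $m_j\geq 1$ and $\EPS_j=0$ otherwise.
Then $m\in O_\EPS$, so $\langle m-\EPS,\tau_\EPS\rangle\geq 0$.
\end{proof}

\section{The plank inequality for an arbitrary convex body and its geometric consequences}\label{sect_main}

Here we state the main theorem and draw two conclusions from it.
Its proof is postponed to Section \ref{sect_proof}.

\begin{THE}\label{th_main}
Let $K\subset\RR^d$ be a convex body and let $\Pi_1,\ldots,\Pi_n$ be planks such that $K\subset\Pi_1\cup\ldots\cup\Pi_n$.
Then
$$\RW_K(\Pi_1)+\ldots+\RW_K(\Pi_n)\geq 1.$$
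\end{THE}

\begin{RM}
For every $K$ equality is attained by suitable parallel planks.
There are also other extremal coverings.
If $t_1,\ldots,t_d>0$ and $\sum_j t_j=1$, then the planks $\lbrace 0\leq x_j\leq t_j\rbrace$ cover the simplex with the vertices $0,e_1,\ldots,e_d$, and their relative widths are $t_1,\ldots,t_d$.
\end{RM}

\subsection{Homothets avoiding hyperplanes}

The following statement is known as Davenport's conjecture.
For centrally symmetric bodies it was proved in \cite{ball}.
The passage to it from the plank inequality is due to Alexander \cite{alexander}, and we repeat it for completeness.

\begin{CRL}\label{crl_davenport}
For every convex body $K\subset\RR^d$ and any $n$ affine hyperplanes there is a translate of $\frac{1}{n+1}K$ which is contained in $K$ and whose interior meets none of these hyperplanes.
\end{CRL}

\noindent
Equally spaced parallel hyperplanes show that the ratio $\frac1{n+1}$ is optimal for each $K$.

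\begin{proof}[Proof of Corollary \ref{crl_davenport}]
Let $0<\lambda<\frac1{n+1}$.
The set $(1-\lambda)x+\lambda K$ meets a hyperplane $\lbrace\langle\cdot,u\rangle=c\rbrace$ iff
$$c-\lambda h_K(u)\leq(1-\lambda)\langle x,u\rangle\leq c+\lambda h_K(-u).$$
Such points $x$ form a plank of relative width $\frac{\lambda}{1-\lambda}<\frac1n$.
By Theorem \ref{th_main} there is $x_\lambda\in K$ for which $(1-\lambda)x_\lambda+\lambda K$ misses all the hyperplanes.
Let $x$ be a limit point of $x_\lambda$ as $\lambda\to\frac1{n+1}$.
The set $\frac n{n+1}x+\frac1{n+1}K$ lies in $K$ and, for each of the hyperplanes, in one of the closed half-spaces bounded by it.
\end{proof}

\subsection{Inscribed parallelepipeds}

\begin{CRL}\label{crl_inscribed}
Let $K\subset\RR^n$ be a convex body and let $\Pi_1,\ldots,\Pi_n$ be planks with linearly independent normals.
If all vertices of the parallelepiped $\Pi_1\cap\ldots\cap\Pi_n$ lie on $\partial K$, then $\sum_j\RW_K(\Pi_j)\geq 1$.
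\end{CRL}

\begin{proof}
By affine invariance we may assume that $\Pi_j=\lbrace 0\leq x_j\leq 1\rbrace$, so that $Q\subset K$.
Suppose that some $x\in K$ belongs to none of the planks.
Then $x$ is an interior point of some $O_\EPS$, and for small $t>0$ the point $\EPS-t(x-\EPS)$ lies in the interior of $Q$.
The vertex $\EPS$ lies strictly between this point and $x$, so it is an interior point of $K$, contrary to the assumption.
Hence the planks cover $K$ and Theorem \ref{th_main} applies.
\end{proof}

\section{Proof of Theorem \ref{th_main} and related remarks}\label{sect_proof}

We first prove an inequality for nef divisors whose support has simple normal crossings.
Then we apply it to admissible polytopes, and finally we pass to coverings.
The source of the inequality is the Hodge index theorem (see \cite[Theorem V.1.9 and Remark V.1.9.1]{hartshorne}):

\begin{THE}\label{th_hodge}
Let $S$ be a connected smooth projective surface, $A$ an ample divisor on $S$ and $\Gamma$ a divisor on $S$ with real coefficients.
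If $A\cdot\Gamma=0$, then $\Gamma\cdot\Gamma\leq 0$.
\end{THE}

In the next two lemmas $Y$ is a connected smooth projective variety of dimension $n\geq 2$, the divisor $B=D_1+\ldots+D_r$ has simple normal crossings, and
$$L=a_1D_1+\ldots+a_rD_r$$
with real numbers $a_1,\ldots,a_r>0$.
The letters $p$, $C$, $S$ denote strata of dimension $0$, $1$, $2$, respectively.
For a stratum $Z$ we put
$$a_Z:=\prod_{i\in I(Z)}a_i,$$
the empty product being $1$.
An intersection number computed on $S$ is marked with the subscript $S$.

\begin{LEM}\label{lem_identity}
Let $y\in\CH^{n-1}$.
On each two-dimensional stratum $S$ consider the divisor
$$\Gamma_S:=\sum_{C\subset S}[C:S]\,a_C\,y_C\,C.$$
Then
\begin{equation}\label{eq_identity}
\sum_S\frac{(\Gamma_S\cdot\Gamma_S)_S}{a_S}=\sum_C a_C\,(L\cdot C)\,y_C^2-\sum_p a_p\,(\delta y)_p^2.
\end{equation}
\end{LEM}

\begin{proof}
We expand the left-hand side as a quadratic form in $y$.

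Fix $C$.
The two-dimensional strata containing $C$ are indexed by $i\in I(C)$: the stratum $S_i$ has $I(S_i)=I(C)\setminus\lbrace i\rbrace$, and so $a_{S_i}=a_C/a_i$.
The curve $C$ is a connected component of the smooth divisor $D_i|_{S_i}$, whence $(C\cdot C)_{S_i}=D_i\cdot C$.
Therefore the coefficient of $y_C^2$ equals
$$a_C\sum_{i\in I(C)}a_i\,(D_i\cdot C)=a_C\,(L\cdot C)-\sum_{i\notin I(C)}a_Ca_i\,(D_i\cdot C).$$
For $i\notin I(C)$ the hypersurface $D_i$ is transversal to $C$, and each point $p\in D_i\cap C$ is a stratum with $a_p=a_Ca_i$.
Every zero-dimensional stratum on $C$ arises in this way from exactly one $i$.
Thus the diagonal terms add up to
\begin{equation}\label{eq_diagonal}
\sum_C a_C\,(L\cdot C)\,y_C^2-\sum_p a_p\sum_{C\ni p}y_C^2.
\end{equation}

Now let $C\neq C'$ be contained in $S$.
If $I(C)=I(C')$, then these curves are disjoint.
Otherwise they are transversal in $S$, and each of their common points is a stratum $p$ with
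$$I(p)=I(C)\cup I(C'),\qquad I(S)=I(C)\cap I(C').$$
For such $p$ we have $a_Ca_{C'}/a_S=a_p$ and, by \eqref{eq_signs},
$$[C:S][C':S]=-[p:C][p:C'].$$
Conversely, two distinct one-dimensional strata passing through a stratum $p$ lie in exactly one common stratum $S$.
Hence the remaining terms add up to
\begin{equation}\label{eq_offdiagonal}
-\sum_p a_p\sum_{C\neq C'}[p:C][p:C']\,y_C\,y_{C'},
\end{equation}
the inner sum being taken over ordered pairs.
As $(\delta y)_p=\sum_{C\ni p}[p:C]\,y_C$, the sum of \eqref{eq_diagonal} and \eqref{eq_offdiagonal} is the right-hand side of \eqref{eq_identity}.
\end{proof}

\begin{LEM}\label{lem_corner}
Assume that $L$ is nef and that $H^0(Y,K_Y+B)=0$.
Let $p_0\in D_1\cap\ldots\cap D_n$, and for $k=1,\ldots,n$ let $C_k$ be the stratum through $p_0$ with $I(C_k)=\lbrace 1,\ldots,n\rbrace\setminus\lbrace k\rbrace$.
If all the numbers $L\cdot C_k$ are positive, then
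$$\sum_{k=1}^n\frac{a_k}{L\cdot C_k}\geq 1.$$
\end{LEM}

\begin{proof}
For a stratum $Z$ let $\chi_Z$ be the function equal to $1$ at $Z$ and to $0$ at the other strata of the same dimension.
Fix any ample divisor $A$ on $Y$ and equip $\CH^{n-1}$ with the inner product
$$(y,y')_A:=\sum_C a_C\,(A\cdot C)\,y_C\,y'_C.$$
By Lemma \ref{lem_surjective} the equation $\delta y=\chi_{p_0}$ has a solution.
We choose the solution $y$ which is orthogonal to $\ker\delta$, and we form the divisors $\Gamma_S$ of Lemma \ref{lem_identity}.

For every $S$ we have $\delta\chi_S\in\ker\delta$, so
$$(A|_S\cdot\Gamma_S)_S=\sum_C[C:S]\,a_C\,(A\cdot C)\,y_C=(y,\delta\chi_S)_A=0.$$
Theorem \ref{th_hodge} gives $(\Gamma_S\cdot\Gamma_S)_S\leq 0$, and from \eqref{eq_identity} we obtain
$$\sum_C a_C\,(L\cdot C)\,y_C^2\leq a_{p_0}.$$
Since $L$ is nef, all terms on the left are non-negative.
We keep only those corresponding to $C_1,\ldots,C_n$.
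As $a_{C_k}=a_{p_0}/a_k$, this yields
$$\sum_{k=1}^n\frac{L\cdot C_k}{a_k}\,y_{C_k}^2\leq 1.$$
On the other hand, $\sum_k[p_0:C_k]\,y_{C_k}=(\delta y)_{p_0}=1$.
By the Cauchy-Schwarz inequality,
$$1\leq\left(\sum_{k=1}^n\frac{L\cdot C_k}{a_k}\,y_{C_k}^2\right)\left(\sum_{k=1}^n\frac{a_k}{L\cdot C_k}\right)\leq\sum_{k=1}^n\frac{a_k}{L\cdot C_k},$$
as required.
\end{proof}

\begin{LEM}\label{lem_polytope}
If $P\subset\RR^n$, $n\geq 2$, is an admissible polytope, then
$$\sum_{k=1}^n\frac1{w_P(e_k)}\geq 1.$$
\end{LEM}

\begin{proof}
Let $\Sigma$ be a fan given by (T1) for the polytopes $P$ and $Q$, and put $Y:=Y_\Sigma$.
Every cone of $\Sigma$ lies in a closed coordinate orthant.
The set $\Sigma(1)$ contains the vectors $\pm e_k$ and, by Observation \ref{obs_admissible} \eqref{obs_facets}, all the vectors $\tau_\EPS$.

\emph{Step 1: a normal crossing divisor.}
Let $\sigma$ be a maximal cone.
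Since it lies in an orthant, \eqref{eq_chart} shows that on $U_\sigma$ one of the functions $z_j$, $z_j^{-1}$ is a monomial $t^{\alpha_j}$ with non-negative exponents $\alpha_j=(\alpha_{j,1},\ldots,\alpha_{j,n})$.
The vectors $\alpha_1,\ldots,\alpha_n$ are linearly independent, because the generators of $\sigma$ are.
In particular, $z_j$ extends to a morphism $Y\to\PP^1$.
Put $H_j:=z_j^{-1}(1)$, so that $H_j\cap U_\sigma=\lbrace t^{\alpha_j}=1\rbrace$.

Take $x\in U_\sigma$ and let $I:=\lbrace i:t_i(x)=0\rbrace$ and $J:=\lbrace j:x\in H_j\rbrace$.
If $j\in J$, then $\alpha_{j,i}=0$ for all $i\in I$, and at the point $x$ we have
$$d(t^{\alpha_j})=\sum_{i\notin I}\alpha_{j,i}\,\frac{dt_i}{t_i}.$$
These covectors, for $j\in J$, and the covectors $dt_i$, $i\in I$, form a linearly independent system.
It follows that $H_j$ is smooth and has no component in $Y\setminus T$.
So it is the closure of $H_j\cap T\simeq(\CC_*)^{n-1}$, and hence it is irreducible.
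It also follows that $\sum_jH_j+\sum_\tau E_\tau$ has simple normal crossings.

\emph{Step 2: the divisor $L$.}
Let $g:=\prod_{j=1}^n(1-z_j^{-1})$.
The divisor of $1-z_j^{-1}$ is the difference of the fibres of $z_j$ over $1$ and over $0$, that is $H_j-\sum_\tau\max\lbrace\langle e_j,\tau\rangle,0\rbrace E_\tau$.
Thus
\begin{equation}\label{eq_div_g}
\DIV g=\sum_{j=1}^nH_j-\sum_{\tau\in\Sigma(1)}h_Q(\tau)E_\tau.
\end{equation}
Define
\begin{equation}\label{eq_L}
L:=\sum_{j=1}^nH_j+\sum_{\tau\in\Sigma(1)}\bigl(h_P(\tau)-h_Q(\tau)\bigr)E_\tau=\DIV g+\sum_{\tau\in\Sigma(1)}h_P(\tau)E_\tau.
\end{equation}
The coefficients of $L$ are non-negative, because $Q\subset P$, and $L$ is nef by (T2).
Let $B$ be the sum of those hypersurfaces which occur in $L$ with a positive coefficient.
By Step 1, $B$ has simple normal crossings.
We number its components so that $D_j=H_j$ for $j\leq n$; then $a_1=\ldots=a_n=1$.
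By Observation \ref{obs_admissible} \eqref{obs_facets}, none of the hypersurfaces $E_{\tau_\EPS}$ is a component of $B$.

\emph{Step 3: the vanishing of $H^0(Y,K_Y+B)$.}
From (T3) and \eqref{eq_div_g} we get
$$K_Y+B-\DIV g=\sum_\tau b_\tau E_\tau,$$
where $b_\tau=h_Q(\tau)$ if $E_\tau$ is a component of $B$, and $b_\tau=h_Q(\tau)-1$ otherwise.
If this divisor had a non-zero section, then by (T4) there would exist $m\in\ZZ^n$ such that
$$\langle m,\tau_\EPS\rangle\leq h_Q(\tau_\EPS)-1\quad\text{for all }\EPS\in\lbrace 0,1\rbrace^n.$$
This is excluded by Observation \ref{obs_admissible} \eqref{obs_hollow}.

\emph{Step 4: the degrees.}
Put $p_0:=(1,\ldots,1)\in T$ and let $C_k$ be as in Lemma \ref{lem_corner}.
The curve $C_k$ is the closure of $\lbrace z\in T:z_j=1\text{ for }j\neq k\rbrace$, so it has two points outside $T$, corresponding to $z_k\to 0$ and $z_k\to\infty$.
Choose a maximal cone $\sigma$ with the first generator $\tau^1=\pm e_k$.
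By \eqref{eq_chart}, the point of $C_k$ with $z_k=\lambda^{\pm1}$ has the coordinates $(\lambda,1,\ldots,1)$ in $U_\sigma$.
Hence $C_k$ meets each of $E_{e_k}$, $E_{-e_k}$ transversally at one point, and it meets no other $E_\tau$.
The second expression in \eqref{eq_L} now gives
$$L\cdot C_k=h_P(e_k)+h_P(-e_k)=w_P(e_k)>0.$$
All assumptions of Lemma \ref{lem_corner} are satisfied, and its conclusion is the desired inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
The case $n=1$ is obvious, so let $n\geq 2$.
Write $\Pi_j=\lbrace x:c_j\leq\langle x,u_j\rangle\leq c_j+\ell_j\rbrace$.
Fix $\eta>0$ and define an affine map $f=(f_1,\ldots,f_n):\RR^d\to\RR^n$ by
$$f_j(x):=\frac{\langle x,u_j\rangle-c_j+\eta}{\ell_j+2\eta}.$$
The set $M:=f(K)$ is compact and convex, possibly with empty interior, and
$$w_M(e_j)=\frac{w_K(u_j)}{\ell_j+2\eta}>0.$$
Since the planks cover $K$, every point of $M$ has a coordinate in the open interval $(0,1)$.
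So $M$ is disjoint from each of the orthants $O_\EPS$.

Fix $\EPS\in\lbrace 0,1\rbrace^n$.
By the separation theorem there is $\tau\in\RR^n$ with $h_M(\tau)<\inf_{x\in O_\EPS}\langle x,\tau\rangle$.
The infimum is finite, so $(2\EPS_j-1)\langle e_j,\tau\rangle\geq 0$ for all $j$, and the infimum is attained at $\EPS$.
Thus
$$h_M(\tau)<\langle\EPS,\tau\rangle.$$
This inequality is preserved by small perturbations of $\tau$ and by multiplication of $\tau$ by positive numbers.
It is therefore satisfied by a primitive vector $\tau_\EPS\in\ZZ^n$ with $(2\EPS_j-1)\langle e_j,\tau_\EPS\rangle>0$ for all $j$.

The admissible polytope $P$ defined by the vectors $\tau_\EPS$ contains $M$.
By Lemma \ref{lem_polytope},
$$\sum_{j=1}^n\frac{\ell_j+2\eta}{w_K(u_j)}=\sum_{j=1}^n\frac1{w_M(e_j)}\geq\sum_{j=1}^n\frac1{w_P(e_j)}\geq 1.$$
Letting $\eta\to 0$ finishes the proof.
\end{proof}

\begin{RM}
The divisor $B$ constructed above may have many zero-dimensional strata other than $p_0$, all of them outside the torus.
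No description of them is needed.
Lemma \ref{lem_surjective} provides a function $y$ for which $\delta y$ vanishes at all these points, and then the curves not passing through $p_0$ enter \eqref{eq_identity} only through non-negative terms.
\end{RM}

\begin{EX}
Let $Y=\PP^n$ and let $L=B$ be the sum of $r\geq n$ hyperplanes in general position.
Then $L\cdot C_k=r$, so the sum in Lemma \ref{lem_corner} equals $n/r$.
The divisor $K_Y+B$ has degree $r-n-1$, so it has no non-zero sections iff $r=n$.
Hence the inequality in Lemma \ref{lem_corner} is sharp, and the assumption $H^0(Y,K_Y+B)=0$ cannot be dropped.
\end{EX}

\section{Applications of Theorem \ref{th_main} in locally convex spaces}\label{sect_infinite}

The bound in Theorem \ref{th_main} depends neither on the dimension nor on the number of planks, so it passes to the limit in both.
For a bounded real function $f$ on a non-empty set $X$ put $\OSC_X f:=\sup_X f-\inf_X f$.

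\begin{PROP}\label{prop_compact}
Let $K$ be a non-empty compact convex subset of a real locally convex Hausdorff space, let $f_1,f_2,\ldots$ be continuous affine functions on $K$, and let $t_1,t_2,\ldots\geq 0$ satisfy $\sum_jt_j\leq\frac12$.
Then there is a point $x\in K$ such that
$$|f_j(x)|\geq t_j\OSC_K f_j,\quad j=1,2,\ldots$$
\end{PROP}

\begin{proof}
We may discard those $j$ for which $t_j\OSC_Kf_j=0$.
The sets
$$\lbrace x\in K:|f_j(x)|\geq\theta\,t_j\OSC_Kf_j\text{ for }j\leq n\rbrace,\quad\theta\in(0,1),\ n\geq 1,$$
are compact and decrease as $\theta$ and $n$ grow.
So it is enough to show that each of them is non-empty.

The set $M:=(f_1,\ldots,f_n)(K)\subset\RR^n$ is a convex body in its affine hull, and no coordinate function is constant on it.
The conditions $|x_j|\leq\theta\,t_j\OSC_Kf_j$ define planks in this affine hull, with relative widths $2\theta t_j$.
The sum of these numbers is at most $\theta<1$, so by Theorem \ref{th_main} the planks do not cover $M$.
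\end{proof}

\begin{EX}
Let $X$ be a non-empty compact Hausdorff space and let $\varphi_1,\varphi_2,\ldots$ be continuous real functions on $X$.
Take any real numbers $m_j$ and any $t_j\geq 0$ with $\sum_jt_j\leq\frac12$.
We apply Proposition \ref{prop_compact} to the weak-* compact set of regular Borel probability measures on $X$.
It gives such a measure $\mu$ for which
$$\left|\int_X\varphi_j\,d\mu-m_j\right|\geq t_j\OSC_X\varphi_j,\quad j=1,2,\ldots$$
The constant $\frac12$ is optimal.
Indeed, let $X=[0,1]$ and $\varphi_j(x)=x$.
If $\sum_jt_j>\frac12$, then the numbers $m_j$ can be chosen so that the intervals $(m_j-t_j,m_j+t_j)$ cover $[0,1]$, and no measure has the above property.
\end{EX}

\end{document}
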